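\documentclass[letterpaper,12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Gm{{\mathbb G}_{\rm m}}
\def\H{{\rm H}}
\def\CH{{\rm CH}}
\def\SB{{\rm SB}}
\def\nr{{\rm nr}}
\def\ind{{\rm ind}}
\def\End{{\rm End}}
\def\cores{{\rm cores}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cU{{\mathcal U}}
\def\cE{{\mathcal E}}
\def\lra{\longrightarrow}

\title{Degree three Galois cohomology and zero-cycles of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $X$ be a smooth projective variety over a field $k$ and let $\ell>\dim(X)+1$ be a prime invertible in $k$. We prove that $X$ has a zero-cycle of degree prime to $\ell$ if and only if $\H^3(F,\mu)\to\H^3(F(X),\mu)$ is injective for all rational function fields $F$ over $k$ and all finite $\ell$-primary Galois modules $\mu$. We also show that the theorem of Colliot-Th\'el\`ene and Skorobogatov on generic diagonal hypersurfaces fails in every cohomological degree $i\geq 4$, however large the dimension.
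\end{abstract}

\section{Introduction}

Let $k$ be a field, let $\ell$ be a prime different from ${\rm char}(k)$, and let $X$ be a smooth, projective, geometrically integral variety over $k$. By a finite module over a field $F$ we mean a finite discrete module for the absolute Galois group of $F$. For an extension $F/k$ and a finite $\ell$-primary module $\mu$ over $F$, consider the restriction map
\begin{equation}\label{res}
\H^i(F,\mu)\lra\H^i_\nr(X_F,\mu)\subset\H^i(F(X),\mu).
\end{equation}
Its kernel is an obstruction to the existence of a zero-cycle of degree prime to $\ell$ on $X$. For $i=2$ it is controlled by the elementary obstruction \cite{CS}, and it often gives no information. Indeed, Colliot-Th\'el\`ene and Skorobogatov \cite[\S 3]{CTS} show that (\ref{res}) is bijective onto $\H^i_\nr(X_F,\mu)$ for $i\leq 2$ and all smooth complete intersections of dimension at least $3$.

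We prove that the obstruction in degree $3$ is complete, for all varieties over all fields, away from small primes. Consider the following properties.

\smallskip

(a) $X$ has a zero-cycle of degree prime to $\ell$.

(b) For every rational function field $F=k(t_1,\ldots,t_r)$ and every finite $\ell$-primary module $\mu$ over $F$, the map $\H^3(F,\mu)\to\H^3(F(X),\mu)$ is injective.

(c) For every extension $F/k$, every central division $F$-algebra of $\ell$-power degree remains a division algebra over $F(X)$.

(d) Some coherent sheaf on $X$ has Euler characteristic prime to $\ell$.

\smallskip

\noindent Our main result, Theorem \ref{main}, says that (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d), and that {\em the four properties are equivalent if $\ell>\dim(X)+1$}. For smaller primes we do not obtain a criterion for (a), but the implications remain useful.

In particular, they apply to the hypersurface $X_K\subset\P^n_K$ given by
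$$x_0^d+a_1x_1^d+\ldots+a_nx_n^d=0$$
over $K=k(a_1,\ldots,a_n)$. The main theorem of \cite{CTS} is that $\H^i(K,\mu)\to\H^i_\nr(X_K,\mu)$ is bijective for $i\leq 3$, $n\geq i+1$ and every finite module $\mu$ over $k$ of order invertible in $k$. It is natural to expect the same for any $i$ once $n$ is large. We show in Theorem \ref{four} that this is false: for all $i\geq 4$, $d\geq 2$ and $n\geq 2$ there are $k$ and $\mu$ for which the kernel is infinite.

For $\ell=2$, Vishik \cite{V}, building on Hoffmann \cite{H}, showed that a variety without zero-cycles of odd degree splits a non-zero symbol over a purely transcendental extension. There the coefficients are constant, but the cohomological degree depends on the variety. Property (c) has been studied through the index reduction formulae for homogeneous varieties, starting with \cite{M} and \cite{SV}. Property (d) was studied by Esnault, Levine and Wittenberg \cite{ELW}. Our link between (b) and (c) rests on the work of Karpenko \cite{K} and Peyre \cite{P} on codimension $2$ cycles on Severi--Brauer varieties. Merkurjev's appendix to \cite{B} gives conditions under which torsion cycles of this kind survive in a function field. We exploit cases where they do not.

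In Section \ref{div} we prove (c)$\Rightarrow$(d) by constructing a division algebra from $X$. The construction is of generalised Clifford type, cf.~\cite{KL}. As in the argument of Florence used in \cite{CTS}, it is controlled by the linearity of an equation in one set of variables. In Section \ref{coho} we prove (b)$\Rightarrow$(c). The main theorem is deduced in Section \ref{crit}, and Section \ref{diag} deals with diagonal hypersurfaces.

\section{Division algebras and Euler characteristics}\label{div}

{\em In this section we assume that $\ell$ divides $\chi(X,\mathcal F)$ for all coherent sheaves $\mathcal F$ on $X$.} Taking direct images, we see that this assumption is preserved by finite extensions of degree prime to $\ell$. So we can assume that $k$ contains a primitive $\ell$-th root of unity $\zeta$. It is also preserved by purely transcendental extensions $E/k$, because $K_0(X)\to K_0(X_E)$ is surjective.

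\subsection{The construction}

Choose a very ample line bundle $\cL$ such that
$$[\cL]-1\in\ell^5K_0(X)$$
and such that $X$ is cut out by forms of degree $\ell$ in the embedding given by $V=\H^0(X,\cL)$. One can take $\cL=\cL_0^{\otimes\ell^a}$ with $\cL_0$ ample and $a$ large, since $[\cL_0]-1$ is nilpotent. Let $R\subset\H^0(X,\cL^{\ell})$ be the span of the products of $\ell$ elements of $V$, and let $\Pi$ be the projective space of lines in $R^\vee$. Evaluation embeds $X$ into $\Pi$. The image contains no line, even after extending $k$, because the degree of each of its curves is divisible by $\ell$. Put
$$s=\dim(R)>\dim(X),\qquad m=2s.$$

Let $E=k(\alpha_1,\ldots,\alpha_m)$ be a rational function field. Write $k'=k(\alpha_1^\ell,\ldots,\alpha_m^\ell)$ and $E_j=k'(\alpha_j)$, and let $N_j$ be the norm of $E_j/k'$. Let $\tau_j\in{\rm Gal}(E/k')$ multiply $\alpha_j$ by $\zeta$ and fix the other variables. Define
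$$\beta_j=\alpha_1\cdots\alpha_{j-1}\tau_j\in\End_{k'}(E),\qquad c_j=(\alpha_1\cdots\alpha_{j-1})^\ell.$$
For $x_j\in E_j$ we have $(x_j\beta_j)^\ell=c_jN_j(x_j)$, and $(x_i\beta_i)(x_j\beta_j)=\zeta(x_j\beta_j)(x_i\beta_i)$ if $i<j$. The Gaussian binomial formula gives the polynomial identity
\begin{equation}\label{cliff}
\Big(\sum_{j=1}^m x_j\beta_j\Big)^\ell=\sum_{j=1}^m c_jN_j(x_j).
\end{equation}

Let $W$ be the affine space over $k'$ attached to $\bigoplus_jV\otimes_kE_j$. The right-hand side of (\ref{cliff}) defines a polynomial map $\Phi\colon W\to R\otimes_kk'$. Let $Z=\Phi^{-1}(0)$. The torus $T=\prod_jR_{E_j/k'}\Gm$ acts on $W$ by $x_j\mapsto x_jy_j/\tau_j(y_j)$ and preserves $\Phi$. The subtorus $T_0=\Gm^m$ acts trivially. We let $G=T\times\Gm$, where the second factor acts on $W$ by homotheties.

Over $E$ we can write $x_j=(x_{j1},\ldots,x_{j\ell})$ with $x_{ji}\in V$, so that
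$$\Phi=\sum_jc_j\,x_{j1}\cdots x_{j\ell}.$$
The group $G_E$ scales each $x_{ji}$ by a character. Write $W_E=W'\times W''$, where $W''$ has the coordinates $x_{1\ell},\ldots,x_{m\ell}$ and $W'$ has the remaining ones. Each point $w\in W'$, with residue field $\kappa(w)$, defines a $\kappa(w)$-linear map $\Phi_w$ from $W''$ to $R$.

\begin{lem}\label{strata}
There are $G_E$-stable closed subsets $\Sigma\subset\Delta\subset W'$ such that

{\rm (i)} ${\rm codim}(\Delta)>s$ and ${\rm codim}(\Sigma)>m+s$;

{\rm (ii)} if $w\notin\Delta$, then $\Phi_w$ is surjective;

{\rm (iii)} if $w\in\Delta\setminus\Sigma$, then the image of $\Phi_w$ is the hyperplane of sections vanishing at a unique point $p\in X(\kappa(w))$, and for each $j$ at least one of $x_{j1},\ldots,x_{j,\ell-1}$ vanishes at $p$.
\end{lem}
{\em Proof.} Let $I\subset\Pi_E\times W'$ be the closed set given by $u\circ\Phi_w=0$. Its fibre over a geometric point $u$ of $\Pi$ is $B_u^m$, where
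$$B_u=\{(x_1,\ldots,x_{\ell-1})\in V^{\ell-1}\ |\ u(x_1\cdots x_{\ell-1}V)=0\}.$$
If $u\in X$, then $B_u$ is the union of the hyperplanes $x_i(u)=0$.

We claim that otherwise ${\rm codim}(B_u)\geq 2$. The polynomial $u(x_1\cdots x_\ell)$ is non-zero, multilinear and symmetric. Its irreducible factors involve disjoint sets of the vector variables, so they define a partition of $\{1,\ldots,\ell\}$ invariant under the symmetric group. If $B_u$ contains a hypersurface, then some factor does not involve $x_\ell$, so the partition consists of singletons. By symmetry, $u(x_1\cdots x_\ell)=\lambda(x_1)\cdots\lambda(x_\ell)$ for a linear form $\lambda$ on $V$. All equations of $X$ of degree $\ell$ then vanish at $\lambda$. Thus $u\in X$, which proves the claim.

Let $\Delta$ be the image of $I$ in $W'$, and let $\Sigma$ be the closure of the image of the part of $I$ lying over $\Pi\setminus X$. Then ${\rm codim}(\Sigma)\geq 2m-(s-1)$, and the image of the part over $X$ has codimension at least $m-\dim(X)$. This gives (i) and (ii). If $w\in\Delta\setminus\Sigma$, the fibre $I_w$ is a non-empty linear subspace contained in $X$, hence a rational point. This gives (iii). \hfill $\Box$

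\medskip

Over $W'\setminus\Delta$ the scheme $Z_E$ is a vector bundle. Every component of $Z_E$ has codimension at most $s$ in $W_E$, so none lies over $\Delta$. Hence $Z$ is a geometrically irreducible, generically smooth complete intersection of codimension $s$. In particular, it is integral, of degree $\ell^s$.

The vectors $x_{ji}$ with $i<\ell$ are non-zero at the generic point of $Z_E$. By symmetry so are the $x_{j\ell}$. Therefore $T/T_0$ acts generically freely on $Z$.

\subsection{Equivariant sheaves}

We use localisation and homotopy invariance for Grothendieck groups of equivariant coherent sheaves \cite{T}. The group $K_0^{G_E}(W_E)$ is the representation ring
$$\Lambda=\Z[y_{ji}^{\pm1},t^{\pm1}].$$
Here $y_{j1},\ldots,y_{j\ell}$ are the characters of $T_E$ occurring in $E_j\otimes_{k'}E$, and $t$ is the character of $\Gm$ on linear functions on $W$. Let $\mathfrak m\subset\Lambda$ be the augmentation ideal. The class of a sheaf supported in codimension at least $c$ lies in $\mathfrak m^c$. Indeed, Gr\"obner degeneration reduces this to the case of coordinate subspaces, see \cite[\S 8.5]{MiS}.

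Let $\cK$ be the kernel of the surjection $R\otimes\cO_X\to\cL^\ell$, and put
$$\kappa=\sum_i(-t^\ell)^i[\wedge^i\cK^\vee],\qquad\text{so that}\qquad \kappa\cdot(1-t^\ell[\cL^{-\ell}])=(1-t^\ell)^s.$$
We extend the Euler characteristic to a $\Lambda$-linear map $\chi\colon K_0(X_E)\otimes\Lambda\to\Lambda$.

\begin{lem}\label{ideal}
The class of every $G_E$-equivariant coherent sheaf on $Z_E$ lies in the ideal
$$J=(1-t^\ell)^s\Lambda+\chi\big(\kappa\cdot(K_0(X_E)\otimes\Lambda)\big)+\mathfrak m^{m+s+1}.$$
\end{lem}
{\em Proof.} The part of $Z_E$ over $W'\setminus\Delta$ is a vector bundle over an open subset of a representation. Its equivariant Grothendieck group is thus generated over $\Lambda$ by the structure sheaf. Since $[\cO_Z]=(1-t^\ell)^s$, it suffices to treat sheaves supported over $\Delta$.

By the prime filtration of graded modules, it is enough to show that $[\cO_Y]\in J$ for every $G_E$-stable integral closed subscheme $Y\subset Z_E$ lying over $\Delta$. We use induction on $\dim(Y)$. If $Y$ lies over $\Sigma$, then $[\cO_Y]\in\mathfrak m^{m+s+1}$. Suppose it does not.

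For a map $\iota\colon\{1,\ldots,m\}\to\{1,\ldots,\ell-1\}$ define
$$W'_\iota=\{(p,w)\in X_E\times W'\ |\ x_{j,\iota(j)}(p)=0\text{ for all }j\}.$$
This is an equivariant vector bundle over $X_E$, where $G_E$ acts trivially on $X_E$. On $W'_\iota\times W''$ the map $\Phi$ is a section of the pullback of $\cK$. Let $Z_\iota$ be its zero scheme, and let $\xi$ be the alternating sum of its Koszul homology sheaves, viewed as a class on $Z_\iota$. The direct image of $\xi$ in $W'_\iota\times W''$ is the pullback of $\kappa$.

By Lemma \ref{strata} (iii), away from $\Sigma$ the scheme $Z_\iota$ is a vector bundle over an open subset of $W'_\iota$, and $\xi$ is the class of its structure sheaf. So every equivariant class on $Z_\iota$ is the sum of a class $\gamma\xi$, with $\gamma\in K_0(X_E)\otimes\Lambda$, and a class supported over $\Sigma$. Pushing forward first to $X_E\times W_E$ and then to $W_E$, we see that its image in $\Lambda$ belongs to $J$.

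Again by Lemma \ref{strata} (iii), for some $\iota$ the generic point of $Y$ has a preimage in $Z_\iota$. This preimage is unique and has the same residue field. Its closure $\widetilde Y$ is $G_E$-stable, and $\widetilde Y\to Y$ is projective and birational. The direct image of $[\cO_{\widetilde Y}]$ differs from $[\cO_Y]$ by a class supported on a proper closed subset of $Y$. We conclude by induction. \hfill $\Box$

\begin{prop}\label{rank}
Let $\cN$ be a $G$-equivariant coherent sheaf on $Z$, defined over $k'$, on which each factor of $T_0=\Gm^m$ acts with weight $1$. Then the generic rank $r$ of $\cN$ is divisible by $\ell^m$.
\end{prop}
{\em Proof.} Let $P(y,t)\in\Lambda$ be the class of $\cN$. It is the character of the virtual representation $\sum(-1)^i{\rm Tor}_i^{k'[W]}(\cN,k')$ of $G$. Hence, for each $j$, it is homogeneous of degree $1$ in $y_{j1},\ldots,y_{j\ell}$, and it is invariant under the cyclic permutation of these variables induced by $\tau_j$.

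Consider the $\Z[t^{\pm1}]$-linear map
$$D\colon\Lambda\to\Z[t^{\pm1}],\qquad D(Q)=\frac{\partial^mQ}{\partial y_{11}\cdots\partial y_{m1}}\Big|_{y=1}.$$
Euler's identity gives $P=\prod_j\big(\sum_iy_{ji}\,\partial/\partial y_{ji}\big)P$. Expand the product and set $y=1$. By cyclic invariance, each of the $\ell^m$ terms equals $D(P)$. Thus $P(1,t)=\ell^mD(P)$.

Put $z=1-t$. The graded module $\cN$ has multiplicity $r\ell^s$, so $P(1,t)=r\ell^sz^s+O(z^{s+1})$. Therefore $D(P)/(1-t^\ell)^s$ is regular at $z=0$, with value $r/\ell^m$. On the other hand, $D(\mathfrak m^{m+s+1})\subset(z^{s+1})$. Write $\nu=[\cL^{-\ell}]-1$; this class is nilpotent and lies in $\ell^5K_0(X)$. Lemma \ref{ideal} now gives
\begin{equation}\label{laurent}
\frac r{\ell^m}+O(z)=f(t)+\sum_{i\geq0}\frac{t^{\ell i}\,\chi(\nu^i\gamma)}{(1-t^\ell)^{i+1}}
\end{equation}
for some $f\in\Z[t^{\pm1}]$ and $\gamma\in K_0(X_E)[t^{\pm1}]$.

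We have $(1-t^\ell)^{-1}\in(\ell z)^{-1}\Z[[z/\ell]]$. So in the $i$-th term of the sum, the coefficients of the non-positive powers of $z$ lie in $\ell^{5i-2(i+1)}\Z$. For $i\geq1$ they are multiples of $\ell$.

By the assumption of this section, $\chi(\gamma)=\ell(g_0+g_1z+\ldots)$ with $g_0,g_1\in\Z$. The term with $i=0$ is therefore
$$g_0z^{-1}+\Big(g_1+\frac{\ell-1}2g_0\Big)+O(z).$$
The left-hand side of (\ref{laurent}) has no pole, so $\ell$ divides $g_0$. Hence the constant term of the right-hand side is an integer, also when $\ell=2$. \hfill $\Box$

\begin{theo}\label{algebra}
If $\ell$ divides the Euler characteristic of every coherent sheaf on $X$, then there are an extension $L/k$ and a central division $L$-algebra $A$ of $\ell$-power degree such that $A_{L(X)}$ is not a division algebra.
\end{theo}
{\em Proof.} Let $(y_j)\in T$ act on the $k'$-vector space $E$ as multiplication by $y_1\cdots y_m$, and on $\End_{k'}(E)$ by conjugation. Put $L=k'(Z)^T$, and let $A$ be the $L$-algebra of $T$-equivariant rational maps from $Z$ to $\End_{k'}(E)$. Since $T/T_0$ acts generically freely, $A$ is the twist of $\End_{k'}(E)$ by a $T/T_0$-torsor over $L$. Thus $A$ is central simple of degree $\ell^m$.

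The map $\theta=\sum x_j\beta_j$ is equivariant, so it is a non-zero element of $A\otimes_kV$. A generic trivialisation of $\cL$ embeds $V$ into $k(X)$, and $\theta$ becomes a non-zero element of $A_{L(X)}$. By (\ref{cliff}) and the definition of $Z$ we have $\theta^\ell=0$. So $A_{L(X)}$ is not a division algebra.

Suppose that $A$ has an idempotent other than $0$ and $1$. Its image is a subspace of $E\otimes_{k'}k'(Z)$ of dimension $r$, with $0<r<\ell^m$. The intersection of this subspace with $E\otimes_{k'}k'[Z]$ is a $T$-stable submodule of rank $r$. Let $\cN$ be its associated graded module for the filtration by degree. Then $\cN$ is a $G$-stable submodule of $E\otimes_{k'}k'[Z]$ with the same multiplicity, hence of rank $r$. This contradicts Proposition \ref{rank}. So $A$ is a division algebra. \hfill $\Box$

\section{From division algebras to cohomology classes}\label{coho}

We write $\SB(C)$ for the Severi--Brauer variety of a central simple $F$-algebra $C$, and $\SB_n(C)$ for the variety of its right ideals of reduced dimension $n$. Let $C$ have exponent $\ell$. We use two known results.

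By a theorem of Peyre \cite{P}, see also \cite{Ka}, the homology of the complex
\begin{equation}\label{peyre}
F^\times\xrightarrow{\ \cup[C]\ }\H^3(F,\Q_\ell/\Z_\ell(2))\lra\H^3(F(\SB(C)),\Q_\ell/\Z_\ell(2))
\end{equation}
is isomorphic to the torsion subgroup of $\CH^2(\SB(C))$. This homology depends only on the Brauer class of $C$.

By a theorem of Karpenko \cite[Prop.~5.3]{K}, the group $\CH^2(\SB(C))$ is torsion-free if $C$ is a division algebra which is decomposable, that is, a tensor product of two algebras of smaller degree.

\subsection{Torsion cycles of codimension 2}

The following statement is a variant of Karpenko's results on generic algebras. We need it for an arbitrary $C$, so we give a proof.

\begin{prop}\label{torsion}
Let $C$ be a central division $F$-algebra of exponent $\ell$ and degree $N$. Let $n$ be a power of $\ell$ such that $\ell^3\leq n<N$. Put $S=\SB(C)$ and $Y=\SB_n(C)$. Then $\CH^2(S_{F(Y)})$ has non-zero torsion.
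\end{prop}
{\em Proof.} Over a separable closure, $\overline S$ is $\P^{N-1}$, with hyperplane class $h$, and $\overline Y$ is a Grassmannian, with tautological subbundle $\cU$ of rank $n$. The bundle $\cE=\cU\boxtimes\cO(1)$ is defined over $F$, and $Y\times S\to S$ is a Grassmann bundle with tautological subbundle $\cE$. The group $\CH^2(\overline Y\times\overline S)$ has the basis
$$c_2(\cU),\quad c_1(\cU)^2,\quad c_1(\cU)h,\quad h^2.$$
Let $\varepsilon$ be the coefficient of $c_2(\cU)$. It vanishes on products of divisors, so $\varepsilon\circ c_2=-\varepsilon\circ{\rm ch}_2$ is additive on $K_0$.

Write the image of $\xi\in K_0(Y\times S)$ over the separable closure as $\sum_{w=0}^{N-1}\xi_w\,[\cO(w)]$, with $\xi_w\in K_0(\overline Y)$. We claim that
\begin{equation}\label{congr}
\varepsilon(c_2(\xi))\equiv\sum_{\ell\nmid w}w^2\,{\rm rk}(\xi_w)/n\pmod\ell,
\end{equation}
where the terms of the sum are integers.

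By \cite[\S 8]{Q}, the subgroup $K_0(S)\subset K_0(\overline S)$ contains the classes $\ind(C^{\otimes j})[\cO(j)]$ for all $j$, and those with $0\leq j<N$ form a basis. Comparing indices in $K_0(\overline S)$, we see that any $N$ consecutive values of $j$ give a basis. Moreover, $K_0(Y\times S)$ is generated over $K_0(S)$ by the classes $m_\lambda(\cE)$, where $m_\lambda$ runs through the monomial symmetric polynomials in $n$ variables. So it is enough to check (\ref{congr}) for
$$\xi=e\cdot m_\lambda(\cU)[\cO(w)],\qquad 0\leq w<N,$$
where $e=1$ if $w\equiv|\lambda|\bmod\ell$, and $e=N$ otherwise. If $e=N$, both sides are divisible by $\ell$.

Let $e=1$. Let $\rho=(\rho_1,\ldots,\rho_n)$ run through the distinct permutations of $\lambda$. Their number is $r={\rm rk}(\xi)$. Put $a=\sum_\rho\rho_1^2$ and $b=\sum_\rho\rho_1\rho_2$. A computation with Chern roots gives $\varepsilon(c_2(\xi))=a-b$. By symmetry,
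$$a+(n-1)b=|\lambda|\sum_\rho\rho_1,\qquad n\sum_\rho\rho_1=r|\lambda|.$$
If $\ell$ divides $|\lambda|$, then $\ell$ divides $a-b$. Otherwise $n$ divides $r$ and $a-b\equiv|\lambda|^2r/n\bmod\ell$. This proves (\ref{congr}).

The kernel of the surjection $\CH^2(Y\times S)\to\CH^2(S_{F(Y)})$ is generated by the subvarieties $\Gamma$ of codimension $2$ that do not dominate $Y$. For $\xi=[\cO_\Gamma]$ all the $\xi_w$ have rank $0$, and $c_2(\xi)=-[\Gamma]$. By (\ref{congr}), the map $\varepsilon$ induces a homomorphism $\CH^2(S_{F(Y)})\to\Z/\ell$.

Let $\eta\in{\rm Pic}(S)$ be the class which is geometrically $\ell h$. Since $\ell^2$ divides $\binom n2$, we can form the class
$$c_2(\cE)-\ell^{-2}\tbinom n2\,\eta^2.$$
The value of $\varepsilon$ on it is $1$, so its restriction to $S_{F(Y)}$ is non-zero. Over a splitting field $\cE$ becomes $\cO(1)^{\oplus n}$ and this restriction vanishes. Hence it is a torsion element. \hfill $\Box$

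\subsection{Finite coefficients}

The homology of (\ref{peyre}) is only a subquotient of a Galois cohomology group. The next lemma allows us to replace it by a subgroup.

\begin{lem}\label{module}
Let $L$ be a field and let $q$ be an integer invertible in $L$. Let $M^\bullet=[M^0\to M^1]$ be a complex of finite modules over $L$ killed by $q$, and let $\delta\in\H^3(L,M^\bullet)$ be non-zero. Then there are a finite module $M$ over $L(t)$ killed by $q$ and a morphism $M^\bullet\to M$ in the derived category over $L(t)$ such that the image of $\delta$ in $\H^3(L(t),M)$ is non-zero.
\end{lem}
{\em Proof.} Let $u^q=t$. Let $Q$ be the module over $L(t)$ induced from the restriction of $M^1$ to $L(u)$. The trace $Q\to M^1$ is surjective. Hence, with $M=M^0\times_{M^1}Q$, the map $[M\to Q]\to M^\bullet$ is a quasi-isomorphism. The projection $[M\to Q]\to M$ defines our morphism.

Suppose that it kills $\delta$. Then $\delta$ comes from $\H^2(L(t),Q)=\H^2(L(u),M^1)$. Passing to completions, we find that over $L((t))$ the class $\delta$ is the image of $\cores(\xi)$ for some $\xi\in\H^2(L((u)),M^1)$. By \cite[\S 7]{Se} we can write $\xi=\xi_0+(u)\cup\xi_1$ with $\xi_0$ and $\xi_1$ defined over $L$. Thus
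$$\cores(\xi)=q\xi_0+(\pm t)\cup\xi_1=(\pm t)\cup\xi_1.$$
So $\delta$ vanishes over $L((v))$, where $v^q=\pm t$. This is impossible, because the map from the absolute Galois group of $L((v))$ to that of $L$ has a section. \hfill $\Box$

\begin{theo}\label{class}
Suppose that for some extension $F/k$ there is a central division $F$-algebra $C$ of $\ell$-power degree such that $C_{F(X)}$ is not a division algebra. Then there are a rational function field $F_0=k(t_1,\ldots,t_r)$ and a finite $\ell$-primary module $\mu$ over $F_0$ such that $\H^3(F_0,\mu)\to\H^3(F_0(X),\mu)$ is not injective.
\end{theo}
{\em Proof.} We can assume that $F$ is finitely generated over $k$ and contains the $\ell$-th roots of unity. By \cite{SV}, the index of $C$ over $F(\SB(C^{\otimes\ell}))$ is the greatest common divisor of the integers $\ind(C^{\otimes(1+j\ell)})$, which is $\ind(C)$. So we can assume that $C$ has exponent $\ell$.

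Next, adjoin six variables $u_j,v_j$ to $F$ and tensor $C$ with the three symbol algebras $(u_j,v_j)$ of degree $\ell$. This operation takes division algebras to division algebras. Now $C_{F(X)}$ is a matrix algebra over a decomposable division algebra $C'$ of degree $n$, where $\ell^3\leq n<\deg(C)$.

Let $Y=\SB_n(C)$ and $L=F(Y)$. By Proposition \ref{torsion}, the complex (\ref{peyre}) is not exact over $L$. The variety $Y$ has an $F(X)$-point, so $L(X)$ is purely transcendental over $F(X)$. Hence $C'_{L(X)}$ is a decomposable division algebra. By Karpenko's theorem, (\ref{peyre}) is exact over $L(X)$.

For $q$ a power of $\ell$, the map $\H^3(-,\mu_q^{\otimes2})\to\H^3(-,\Q_\ell/\Z_\ell(2))$ is injective on fields \cite{MS}. So for some such $q$ we obtain $\delta_0\in\H^3(L,\mu_q^{\otimes2})$ with
$$\delta_0\notin[C]\cup\H^1(L,\mu_q),\qquad(\delta_0)_{L(X)}\in[C]\cup\H^1(L(X),\mu_q).$$
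Represent $[C]\in\H^2(L,\mu_q)$ by a $2$-extension of $\Z/q$ by $\mu_q$ consisting of finite modules killed by $q$. Twisting by $\mu_q$ gives an exact sequence
$$0\to\mu_q^{\otimes2}\to M^0\to M^1\to\mu_q\to0.$$
Over any extension of $L$, the kernel of $\H^3(-,\mu_q^{\otimes2})\to\H^3(-,M^\bullet)$ is $[C]\cup\H^1(-,\mu_q)$. Thus the image $\delta$ of $\delta_0$ in $\H^3(L,M^\bullet)$ is non-zero and vanishes over $L(X)$. By Lemma \ref{module} there is a finite $\ell$-primary module $M$ for which
\begin{equation}\label{overL}
\H^3(L(t),M)\lra\H^3(L(t)(X),M)
\end{equation}
is not injective.

Finally, $L(t)$ is a finite extension of a rational function field $F_0$ over $k$. Let $\mu$ be the direct image of $M$ to $F_0$. Since $X$ is geometrically integral, $L(t)\otimes_{F_0}F_0(X)=L(t)(X)$. Shapiro's lemma identifies (\ref{overL}) with the map in the statement. \hfill $\Box$

\section{A criterion for zero-cycles}\label{crit}

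\begin{theo}\label{main}
Let $X$ be a smooth, projective, geometrically integral variety over a field $k$, and let $\ell\neq{\rm char}(k)$ be a prime. Each of the following properties implies the next one.

\smallskip

{\rm (a)} $X$ has a zero-cycle of degree prime to $\ell$.

{\rm (b)} $\H^3(F,\mu)\to\H^3(F(X),\mu)$ is injective for all rational function fields $F=k(t_1,\ldots,t_r)$ and all finite $\ell$-primary modules $\mu$ over $F$.

{\rm (c)} For all extensions $F/k$, every central division $F$-algebra of $\ell$-power degree remains a division algebra over $F(X)$.

{\rm (d)} Some coherent sheaf on $X$ has Euler characteristic prime to $\ell$.

\smallskip

\noindent If $\ell>\dim(X)+1$, then the four properties are equivalent.
\end{theo}
{\em Proof.} Assume (a). Then $X$ has a point over an extension $F'/F$ of degree prime to $\ell$. As $X$ is smooth, $F'(X)$ embeds into an iterated Laurent series field over $F'$. Hence $\H^3(F',\mu)\to\H^3(F'(X),\mu)$ is injective, and (b) follows by restriction and corestriction.

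The implications (b)$\Rightarrow$(c) and (c)$\Rightarrow$(d) are Theorems \ref{class} and \ref{algebra}.

In degrees at most $\dim(X)$, the denominators of the Chern character and of the Todd class involve only primes at most $\dim(X)+1$. For larger $\ell$, the Hirzebruch--Riemann--Roch formula therefore shows that (d) implies (a), cf.~\cite{ELW}. \hfill $\Box$

\begin{cor}\label{hyp}
Let $k$ have characteristic zero. Let $X\subset\P^n_k$, where $n\geq2$, be a smooth hypersurface whose degree has no prime factor less than or equal to $n$. Then $X$ has a zero-cycle of degree $1$ if and only if $\H^3(F,\mu)\to\H^3_\nr(X_F,\mu)$ is injective for all rational function fields $F$ over $k$ and all finite modules $\mu$ over $F$.
\end{cor}
{\em Proof.} Necessity is (a)$\Rightarrow$(b). For sufficiency, note that $X$ has a zero-cycle of degree $\deg(X)$, and apply (b)$\Rightarrow$(a) to each prime factor of this degree. \hfill $\Box$

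\begin{rem}{\rm
In (b) one can neither lower the cohomological degree nor omit the variables. Take primes $p$ and $\ell\geq5$, and let $X\subset\P^4_\Q$ be given by $\sum_{j=0}^4p^jx_j^\ell=0$. Looking at $p$-adic valuations, one sees that all closed points of $X$ have degree divisible by $\ell$. But (\ref{res}) is always injective for $i=2$ by \cite[Prop.~3.3]{CTS}, and $\H^3(\Q,\mu)=0$ for every $\mu$ of odd order.}
\end{rem}

\section{Generic diagonal hypersurfaces}\label{diag}

Fix $n\geq2$ and an integer $d\geq2$ invertible in $k$. For non-zero elements $b_1,\ldots,b_n$ of an extension of $k$, let $Y_b\subset\P^n$ be the hypersurface
$$y_0^d+b_1y_1^d+\ldots+b_ny_n^d=0.$$
If $d\leq n$, then $\chi(Y_b,\cO)=1$, so Theorem \ref{algebra} does not apply. However, a suitable division algebra can be written down directly.

\subsection{Cohomology in degree 3}

\begin{prop}\label{three}
Let $\ell$ be a prime factor of $d$, and let $b_1,\ldots,b_n$ be variables. There are a rational function field $F_0=k(b_1,\ldots,b_n,t_1,\ldots,t_r)$ and a finite $\ell$-primary module $\mu$ over $F_0$ such that $\H^3(F_0,\mu)\to\H^3(F_0(Y_b),\mu)$ is not injective.
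\end{prop}
{\em Proof.} Let $\zeta$ be a primitive $\ell$-th root of unity. The skew polynomial ring over $k(\zeta)$ in $e_1,\ldots,e_n$, with $e_ie_j=\zeta e_je_i$ for $i<j$, is a domain. It is finite over the central polynomial subring generated by the elements $b_j=-e_j^\ell$. So its ring of fractions $C$ is a division ring. Its centre $F$ is a finite extension of $k(b_1,\ldots,b_n)$, and its degree is a power of $\ell$.

In $C\otimes_FF(Y_b)$ the element $\theta=\sum_{j=1}^n(y_j/y_0)^{d/\ell}e_j$ satisfies $\theta^\ell=1$. Hence $\prod_{i=1}^\ell(\theta-\zeta^i)=0$, and no factor is zero. Now apply Theorem \ref{class} to $Y_b$ over $k(b_1,\ldots,b_n)$. \hfill $\Box$

\medskip

This does not contradict \cite[Thm.~4.8]{CTS}, where the module is defined over a field of constants independent of the coefficients of the equation. We can return to that setting by raising the cohomological degree by one.

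\subsection{Cohomology in degrees at least 4}

Let $K=k(a_1,\ldots,a_n)$ be a rational function field and let $X_K=Y_a$.

\begin{lem}\label{transfer}
Let $\mu$ be a finite module over $k$ killed by an integer $q$ invertible in $k$. Suppose that $\H^{i-1}(k,\mu)\to\H^{i-1}(k(Y_b),\mu)$ is not injective for some $b_1,\ldots,b_n\in k^\times$. Then the kernel of
$$\H^i(K,\mu\otimes\mu_q)\lra\H^i_\nr(X_K,\mu\otimes\mu_q)$$
is infinite.
\end{lem}
{\em Proof.} Let $\delta\in\H^{i-1}(k,\mu)$ be a non-zero class vanishing over $k(Y_b)$. Put $K_0=k(a_1,\ldots,a_{n-1})$ and $K_1=k(c_1,\ldots,c_{n-1})$, where $c_j^d=a_j/b_j$. The extension $K_1/K_0$ is finite and separable. Since $K_1/k$ is purely transcendental, $\delta_{K_1}\neq0$.

The condition on $c_n\in K_1^\times$ that $\beta=b_nc_n^d$ generates $K_1$ over $K_0$ defines a non-empty Zariski open subset of the $K_0$-vector space $K_1$. So there are infinitely many such $\beta$. For each of them put
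$$\alpha_\beta=\cores_{K_1(a_n)/K}\big((1-a_n/\beta)\cup\delta\big)\in\H^i(K,\mu\otimes\mu_q).$$
On the affine line over $K_0$ with coordinate $a_n$, this class is ramified exactly at the closed point defined by $\beta$. Indeed, the residue field there is $K_1$ and the residue is $\delta_{K_1}$. Hence infinitely many of the $\alpha_\beta$ are distinct.

It remains to show that $\alpha_\beta$ vanishes in the function field of $X_K$. Corestriction commutes with this base change, so it is enough to show that $(1-a_n/\beta)\cup\delta$ vanishes in the function field of $X_K\times_KK_1(a_n)$. Setting $x_n=1$ and solving for $a_n$, we identify this field with $K_1(x_0,\ldots,x_{n-1})$. Then $1-a_n/\beta=f/\beta$, where
$$f=x_0^d+b_1(c_1x_1)^d+\ldots+b_{n-1}(c_{n-1}x_{n-1})^d+b_nc_n^d.$$
The hypersurface $f=0$ in $\A^n_{K_1}$ is isomorphic to an open subset of $Y_b\times_kK_1$, so $\delta$ vanishes at its generic point. Thus $(f/\beta)\cup\delta$ is unramified on $\A^n_{K_1}$. By \cite[Prop.~8.6]{R} it is constant. Its value at the origin is $(1)\cup\delta=0$. \hfill $\Box$

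\begin{theo}\label{four}
Let $k_0$ be a field, let $d\geq2$ be invertible in $k_0$, and let $\ell$ be a prime factor of $d$. For all $n\geq2$ and $i\geq4$ there are a rational function field $k$ over $k_0$ and a finite \'etale commutative group $k$-scheme $\mu$ of $\ell$-power order with the following property. For the generic diagonal hypersurface $X_K\subset\P^n_K$ of degree $d$ over $K=k(a_1,\ldots,a_n)$, the map
$$\H^i(K,\mu)\lra\H^i_\nr(X_K,\mu)$$
has infinite kernel.
\end{theo}
{\em Proof.} Proposition \ref{three}, applied to $k_0$, gives a rational function field $F_0$ over $k_0$, a diagonal hypersurface $Y_b$ over $F_0$, and a non-zero class $\delta$ of degree $3$ with finite $\ell$-primary coefficients that vanishes over $F_0(Y_b)$. Let $k=F_0(z_1,\ldots,z_{i-4})$. The class $\delta\cup(z_1)\cup\ldots\cup(z_{i-4})$ has degree $i-1$ and vanishes over $k(Y_b)$. It is non-zero, as one sees by taking residues. Now apply Lemma \ref{transfer}. \hfill $\Box$

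\begin{rem}{\rm
The module $\mu$ in Theorem \ref{four} depends on $n$. If $n<2^{i-1}$, one can instead take $k=k_0(z_1,\ldots,z_{i-1})$ and $\mu=\mu_\ell^{\otimes i}$. Indeed, the symbol $(z_1,\ldots,z_{i-1})$ vanishes in the function field of every subvariety of Schreieder's Fermat--Pfister hypersurface \cite{Sch}. This is a diagonal hypersurface of degree $d$ in $2^{i-1}$ variables, and Lemma \ref{transfer} applies to its coordinate linear sections. We make no claim about such coefficients when $n\geq2^{i-1}$.}
\end{rem}

\end{document}
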